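# The sketching dimension of the nuclear norm and the other Schatten norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the number of linear measurements needed to approximate the Schatten $p$-norm of an $n\times n$ matrix within a factor $1+\varepsilon$, for every $p>0$ that is not an even integer. For the nuclear norm the answer is $\Theta(\min\{n^2,\ n^2/(\varepsilon\log n)^2\})$. We also show that a factor-$D$ approximation of the nuclear norm needs $n^2/D^4$ measurements up to logarithmic factors, and we find the exact order for $D\le n^{1/10}$.

## 1. Problem and results

For $A\in\mathbb R^{n\times n}$ with singular values $\sigma_i$, let $\|A\|_p=(\sum_i\sigma_i^p)^{1/p}$. The case $p=1$ is the nuclear norm. A *linear sketch* of dimension $k$ is a random linear map $\mathbb R^{n\times n}\to\mathbb R^k$, chosen independently of $A$, together with a measurable decoder that knows the map. Let $k_p(n,D)$ be the least dimension of a sketch whose output $Z$ satisfies
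$$\Pr\big[\,\|A\|_p\le Z\le D\|A\|_p\,\big]\ge 2/3\qquad\text{for every }A .$$
As usual in this model, measurements are real numbers and decoding time is not counted.

### Previous results

Li, Nguyễn and Woodruff [9] began the systematic study of $k_p$. For the nuclear norm they left a gap between $\Omega(n)$ and $O(n^2)$. For even integers $p$ and small fixed $\varepsilon$, the answer is $\Theta(n^{2-4/p})$ [9, 10].

For all other finite $p$, the best bounds are due to Yang [15]. The table compares them with ours at fixed $\varepsilon$. The exponent $a$ is a constant depending on $p$ and $\varepsilon$.

| | Lower bound [15] | Upper bound [15] | This paper |
|---|---|---|---|
| $p=1$ | $n^2/\log^a n$ | $n^2(\log\log n)^2/\log n$ | $\Theta(n^2/\log^2 n)$ |
| $0<p<2$ | $n^2/\log^a n$ | $n^2/\log^{p/8}n$ | $\Theta(n^2/\log^{2p}n)$ |
| $p>2$, not even | $n^2/\log^a n$ | $n^2/\log^{1/p^2}n$ | $\Theta(n^2/\log^4n)$ |

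For large factors $D$, Li and Woodruff [11] gave a nuclear-norm sketch of size $\tilde O(n^2/D^4)$. Their lower bounds concern bilinear norm embeddings. In a different model, Andoni, Krauthgamer and Razenshteyn [1] proved a lower bound of $\Omega(\sqrt n/(D\log n))$ bits. To our knowledge, no lower bound near $n^2/D^4$ was known for general linear sketches when $D$ is polynomial in $n$.

### New results

**Theorem 1.** Fix $\varepsilon_0>0$ and a real $p>0$ that is not an even integer. For all large $n$ and all $0<\varepsilon\le\varepsilon_0$,
$$k_p(n,1+\varepsilon)\asymp\frac{n^2}{\max\{1,\ \varepsilon^{1/p}\log n\}^{2\min(p,2)}} .$$
The constants and the threshold for $n$ depend only on $p$ and $\varepsilon_0$.

**Theorem 2.** There are absolute constants $c,C>0$ such that, for all large $n$ and all $2\le D\le\sqrt n$,
$$\frac{c\,n^2}{D^4\log^3n}\le k_1(n,D)\le\frac{C\,n^2}{D^4\log^2(2n/D^2)} .$$
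If $D\le n^{1/10}$, then $k_1(n,D)\asymp n^2/(D^4\log^2n)$.

For $D>n^{1/10}$ a polylogarithmic gap remains. All our upper bounds use bilinear sketches $A\mapsto GAH^{\mathsf T}$. So in the setting of Theorem 1, general linear sketches beat bilinear ones by at most a constant factor.

### Method and credit

The upper bounds use the idea of Couillet, Tiomoko, Zozor and Moisan [4], who build on Mestre [12]. They write a spectral functional as an integral of a Stieltjes transform. Two successive Marchenko–Pastur changes of variable then express it through an observed spectrum. They also note that, when the dimension exceeds the sample size, the changes of variable reach only part of the negative axis.

We apply this to the two-sided Gaussian sketch (compare [2, 11]) and meet the same restriction. Chebyshev extrapolation extends the accessible range by a factor of order $\log^2n$, and this accounts for the logarithms in Theorem 1. Polynomial approximation was used for related purposes in [7, 15].

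The lower bounds use moment-matching priors [3, 8], as in Yang [15] and in Wang's work on quantum states [14]. Gaussian smoothing and a dominant atom in the prior also appear in [15]. The second-moment computation for a rank-one spike follows [10].

The main new ingredient is Lemma 6: noise of rank $O(\sqrt k)$ blurs any given $k$ linear measurements, with no logarithmic loss. Its proof is a potential argument in the spirit of [13].

## 2. Notation and standard facts

We write $\|\cdot\|$ for the operator norm and $T_d$ for the Chebyshev polynomial of degree $d$. Unnumbered constants $c,C>0$ may change from line to line. In the proof of Theorem 1 they may depend on $p$ and $\varepsilon_0$. Put
$$s=p/2,\qquad q=\lceil s\rceil>s,\qquad \rho=\min(s,1),\qquad \gamma=\max\{1,\varepsilon^{1/p}\log n\}^{2\rho}.$$
Theorem 1 says that $k_p(n,1+\varepsilon)\asymp(n/\gamma)^2$.

A *spectrum* is a nonincreasing vector $t\in[0,\infty)^n$. Let $t(A)$ be the spectrum of squared singular values of $A$, padded with zeros. We use the Stieltjes transform in the form
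$$F_t(u)=\sum_i\frac{ut_i}{1+ut_i}\quad(u>0),\qquad F_A=F_{t(A)} .$$
It satisfies
$$0\le uF_t'(u)\le F_t(u).\tag{1}$$

Let $\phi(x)=\prod_{j=1}^q\frac{jx}{1+jx}$. By partial fractions, $\phi(x)=\sum_{j=1}^qa_j\frac{jx}{1+jx}$ for some constants $a_j$. Since $0<s<q$, scaling gives a constant $\kappa_p>0$ with
$$\sum_it_i^s=\kappa_p\int_0^\infty\sum_i\phi(ut_i)\,\frac{du}{u^{s+1}}=\kappa_p\int_0^\infty\sum_{j=1}^qa_jF_t(ju)\,\frac{du}{u^{s+1}} .\tag{2}$$
This integral along the branch cut plays the role of the contour integral in [4].

We use Gaussian concentration for Lipschitz functions, the Efron–Stein inequality, Weyl's inequalities, and the following three facts.

**(S1)** Let $0\preceq W\preceq I$ with $\operatorname{tr}W\le m$, and let $z_1,\dots,z_m$ be independent $N(0,W/m)$ vectors. Let $R$ be a fixed matrix with $\|R\|\le2$. Each of the bounds
$$\Big\|\sum_jz_jz_j^{\mathsf T}-W\Big\|\le C\Big(\sqrt{\operatorname{tr}W/m}+m^{-1/4}\Big),\qquad \Big|z_1^{\mathsf T}Rz_1-\frac{\operatorname{tr}(RW)}m\Big|\le m^{-1/4}$$
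fails with probability at most $2e^{-c\sqrt m}$. The first is from [6]. The second is the Hanson–Wright inequality.

**(S2)** For $l\le n$, all singular values of an $n\times l$ standard Gaussian matrix are within $\sqrt l+x$ of $\sqrt n$, with probability at least $1-2e^{-x^2/2}$ [5].

**(S3)** (Two-constants theorem.) Let $h$ be analytic with $|h|\le M$ on $|z|\le3/4$. If $|h|\le\eta M$ on $[0,1/2]$, where $\eta\le1$, then $|h|\le\eta^cM$ on $|z|\le1/2$.

## 3. Upper bounds

Let $G,H\in\mathbb R^{m\times n}$ have independent $N(0,1/m)$ entries. The sketch is $GAH^{\mathsf T}$, of dimension $m^2$. Throughout, $m$ exceeds a large absolute constant. Put $\eta(f)=(f/m+m^{-1/4})^{1/2}$.

### 3.1 The two changes of variable

The next lemma is a form of the Marchenko–Pastur equation that needs no assumption on the spectrum.

**Lemma 3.** There is an absolute $c_0\in(0,1/20)$ with the following property. Let $A$ be any matrix with $n$ rows, and let $B=GA$. With probability at least $0.9$, for all $i$ and all $u>0$ with $F_A(u)\le2c_0m$,
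$$\Big|F_B\Big(\frac{u}{1-F_A(u)/m}\Big)-F_A(u)\Big|\le Cm^{3/4},\tag{3}$$
$$|t_i(B)-t_i(A)|\le C\eta(F_A(u))\,\big(t_i(A)+1/u\big).\tag{4}$$

*Proof.* Restricting to the row space of $A$, assume that $\Sigma=A^{\mathsf T}A$ is invertible. First fix $u$ with $f=F_A(u)\le3c_0m$. Let $b_j$ be the rows of $B$, and set
$$z_j=(\Sigma+I/u)^{-1/2}b_j,\qquad W=\Sigma(\Sigma+I/u)^{-1}.$$
Then the $z_j$ are independent $N(0,W/m)$ vectors and $\operatorname{tr}W=f$. All estimates below fail with total probability at most $Cme^{-c\sqrt m}$.

By (S1), $\pm(B^{\mathsf T}B-\Sigma)\preceq C\eta(f)(\Sigma+I/u)$. This gives (4). The argument also works for $u=\infty$, where $f=\operatorname{rank}A$.

For (3), put
$$\alpha=\frac1{1-f/m},\qquad M=I-W+\alpha\sum_jz_jz_j^{\mathsf T},\qquad M_j=M-\alpha z_jz_j^{\mathsf T},\qquad \xi_j=\alpha z_j^{\mathsf T}M_j^{-1}z_j .$$
Since $M^{-1}z_j=M_j^{-1}z_j/(1+\xi_j)$, we have
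$$F_B(\alpha u)=\alpha\sum_jz_j^{\mathsf T}M^{-1}z_j=\sum_j\frac{\xi_j}{1+\xi_j}.$$

If $c_0$ is small, (S1) gives $\|\sum_jz_jz_j^{\mathsf T}-W\|\le1/4$ and $|z_j|^2\le1/4$ for all $j$. Hence $M_j\succeq I/2$. Let $g_l=\operatorname{tr}(W^lM^{-1})/m\in[0,2f/m]$. The matrix $M_j^{-1}-M^{-1}$ has rank at most one and norm at most $2$. Applying (S1) conditionally on $M_j$ therefore gives
$$z_j^{\mathsf T}W^{l-1}M_j^{-1}z_j=g_l+O(m^{-1/4})\qquad(l=1,2).$$

Put $\chi=1+\alpha g_1$. Expanding the last factor in $f=\operatorname{tr}(WM^{-1}M)$ and dividing by $m$ yields
$$1-\frac1\alpha=g_1-g_2+\frac{\alpha g_2}{\chi}+O(m^{-1/4}).$$
Equivalently, $(\chi-\alpha)(1/\alpha-g_2/\chi)=O(m^{-1/4})$. The second factor is at least $1-3f/m\ge1/2$. So $1+\xi_j=\alpha+O(m^{-1/4})$ for all $j$, which proves (3) for this $u$.

To cover all $u$, take a union bound over the points where $F_A(u)$ is an integer between $1$ and $\min\{\operatorname{rank}A,\lceil2c_0m\rceil\}$, allowing $u=\infty$. Estimate (4) at any $u$ follows from (4) at the next grid point. Both terms in (3) increase with $u$. Both vanish at $0$, and both tend to $\operatorname{rank}A$ when $\infty$ is a grid point. So (3) extends between grid points at an additive cost of $1$. ∎

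Say that a spectrum $t$ **fits** a spectrum $y$ if, for all $i$ and all $u>0$ with $F_t(u)<c_0m$,
$$\Big|F_y\Big(\frac{u}{(1-F_t(u)/m)^2}\Big)-F_t(u)\Big|\le C_1m^{3/4},\tag{F1}$$
$$|y_i-t_i|\le C_1\eta(F_t(u))\,(t_i+1/u).\tag{F2}$$

For a suitable absolute $C_1$, the spectrum $t(A)$ fits $y=t(GAH^{\mathsf T})$ with probability at least $0.8$. To see this, apply Lemma 3 to $(A,G)$ and then to $(B^{\mathsf T},H)$. With $v=u/(1-F_A(u)/m)$, the first application gives
$$F_B(u)\le F_B(v)=F_A(u)+O(m^{3/4})\le2c_0m.$$
The second application at $u$ gives (F2). At $v$ it gives (F1), except that the argument of $F_y$ is off by a factor $1+O(m^{-1/4})$. By (1) and $F_y\le m$, this costs $O(m^{3/4})$.

**The decoder** outputs
$$Z=\sup\Big\{\big(\textstyle\sum_i\hat t_i^{\,s}\big)^{1/p}:\ \hat t\text{ fits }y\Big\}.$$
Fitting is a closed relation, so $Z$ is measurable. It is also invariant under a common rescaling of $t$ and $y$. When $t(A)$ fits $y$, we have $Z\ge\|A\|_p$. It remains to compare two spectra that fit the same $y$.

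### 3.2 Continuation beyond the accessible range

**Lemma 4.** There are absolute $c_1,c_2>0$ such that the following holds with $d=\lfloor c_1\log m\rfloor$. Suppose $t$ and $\hat t$ fit $y$, and $F_t(u_0),F_{\hat t}(u_0)\le c_0m/3$. Then $\Delta=F_t-F_{\hat t}$ satisfies $|\Delta|\le Cm^{3/4}$ on $(0,u_0]$, and for all $u>0$,
$$|\Delta(u)|\le2e^{-2d\sqrt{u_0/u}}\big(F_t(u)+F_{\hat t}(u)\big)+m^{1-c_2}.\tag{5}$$

*Proof.* Let $u\le u_0$ and $v=u(1-F_t(u)/m)^{-2}\le2u$. By (1), $F_{\hat t}(2u)<c_0m$. By continuity, some $\hat u\le2u$ satisfies $\hat u(1-F_{\hat t}(\hat u)/m)^{-2}=v$. Using (F1) twice gives $|F_t(u)-F_{\hat t}(\hat u)|\le2C_1m^{3/4}$. Hence $\hat u/u=1+O(m^{-1/4})$, and (1) gives $|\Delta(u)|\le Cm^{3/4}$.

Now rescale so that $u_0=1$. Put $w_i=t_i/(1+t_i)$, and define $\hat w_i$ likewise. Then
$$F_t(u)=\sum_ig_u(w_i),\qquad g_u(w)=\frac{uw}{1+(u-1)w}.$$
Consider
$$h(z)=\frac{\Delta(1-z)}{1-z}=\sum_{j\ge1}z^{j-1}\sum_i\big(w_i^j-\hat w_i^j\big).$$
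Since $\sum_i(w_i+\hat w_i)\le m$, we have $|h|\le4m$ on $|z|\le3/4$. On $[0,1/2]$ we have $|h|\le Cm^{3/4}$. By (S3) and Cauchy's estimate, there is an absolute $c_2\in(0,1/8)$ with
$$\Big|\sum_i(w_i^j-\hat w_i^j)\Big|\le C2^jm^{1-2c_2}\qquad(j\ge1).\tag{6}$$

For $u>1$ define
$$P_u(w)=g_u(w)\left(1-\frac{T_d(1-2w)}{T_d\big(\frac{u+1}{u-1}\big)}\right).$$
The bracket vanishes at the pole of $g_u$. So $P_u$ is a polynomial of degree at most $d$, with $P_u(0)=0$ and $|P_u|\le2$ on $[0,1]$. Its coefficients are therefore at most $C^d$ in absolute value. If $c_1$ is small, (6) gives $|\sum_i(P_u(w_i)-P_u(\hat w_i))|\le m^{1-c_2}$.

Finally,
$$T_d\Big(\frac{u+1}{u-1}\Big)\ge\frac12\Big(\frac{\sqrt u+1}{\sqrt u-1}\Big)^d\ge\frac12e^{2d/\sqrt u}.$$
Thus $|g_u-P_u|\le2e^{-2d/\sqrt u}g_u$ on $[0,1]$, and (5) follows. ∎

### 3.3 The upper bound in Theorem 1

Take $m=\lceil C_2n/\gamma\rceil$ with $C_2$ large. If $m\ge n$, store $A$. Otherwise $\gamma>1$, so $\varepsilon\ge\log^{-p}n$ and $\gamma^{s/\rho}=\varepsilon\log^pn$. Also $m\ge cn/\log^2n$.

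Let $t$ and $\hat t$ fit $y$, not both zero. Rescale so that $\max(\sum t_i^s,\sum\hat t_i^{\,s})=n$. Then
$$F_t(u),\ F_{\hat t}(u)\le nu^\rho .$$
For $s<1$ this follows from $x/(1+x)\le x^s$. For $s>1$ it follows from $x/(1+x)\le x$ and Jensen's inequality. So Lemma 4 applies with $u_0=(c_0m/(3n))^{1/\rho}$. Put $\kappa=c_2/(4s)$ and split the integral (2) at $u_1=n^{-2\kappa}$.

*The range $u\ge u_1$.* By (5) and $F\le n$, this range contributes to $|\sum t_i^s-\sum\hat t_i^{\,s}|$ at most
$$Cn(d^2u_0)^{-s}+Cn^{1-c_2}u_1^{-s}\le CC_2^{-s/\rho}\varepsilon n+Cn^{1-c_2/2},$$
with $C$ independent of $C_2$.

*The range $u<u_1$.* This contributes $\sum_i(\Psi(t_i)-\Psi(\hat t_i))$, where $\Psi(x)=\kappa_p\int_0^{u_1}\phi(ux)u^{-s-1}du$. The function $\Psi$ is increasing and satisfies
$$\Psi(x)\le Cx^s\min\{1,(u_1x)^{q-s}\},\qquad \Psi(ax)\le a^q\Psi(x)\quad(a\ge1).$$
Indices with $\max(t_i,\hat t_i)\le n^\kappa$ therefore contribute $O(n^{1-\kappa(q-s)})$. Using (F2) for both spectra at $u=n^{-\kappa}$ gives
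$$|t_i-\hat t_i|\le n^{-c}(t_i+\hat t_i+n^\kappa).$$
So the remaining indices have $\hat t_i/t_i=1+O(n^{-c})$, and they contribute $O(n^{1-c})$.

The two sums thus differ by at most $n(CC_2^{-s/\rho}\varepsilon+n^{-c})$, and $n^{-c}=o(\varepsilon)$. For $C_2$ large, $Z\le(1+\varepsilon)\|A\|_p$ whenever $t(A)$ fits $y$. ∎

### 3.4 The upper bound in Theorem 2

Let $t$ and $\hat t$ fit $y$, and put $\nu=\sum\sqrt{t_i}$. We show that
$$\sum_i\sqrt{\hat t_i}\le C\nu\Big(1+\sqrt{n/(m\log m)}\Big).\tag{7}$$

Fix $c_3\le c_0/3$ so small that $C_1\eta(c_3m)\le1/2$ for large $m$. If $\max(F_t,F_{\hat t})$ never reaches $c_3m$, then (F2) with $u\to\infty$ gives $\hat t_i\le3t_i$, and (7) holds.

Otherwise rescale so that this maximum equals $c_3m$ at $u_0=1$. Then (F2) gives $\hat t_i\le3t_i+2$. The first claim of Lemma 4 gives $\nu\ge F_t(1)\ge c_3m/2$. Then (5) gives $F_{\hat t}\le2F_t$ on $[1,d^2]$. Split the indices into three groups.

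* If $\hat t_i>4$, then $\hat t_i\le6t_i$. These indices contribute at most $\sqrt6\,\nu$.
* If $d^{-2}<\hat t_i\le4$, then $\sqrt{\hat t_i}\le C\int_1^{d^2}\frac{u\hat t_i}{1+u\hat t_i}u^{-3/2}du$. These contribute at most $C\int_0^\infty F_t(u)u^{-3/2}du\le C\nu$.
* The remaining $\hat t_i$ sum to at most $2F_{\hat t}(d^2)/d^2\le4\nu/d$, because $F_t(u)\le\nu\sqrt u$. By Cauchy–Schwarz they contribute at most $2\sqrt{n\nu/d}\le C\nu\sqrt{n/(md)}$.

This proves (7). For $D$ above a large constant, take $m=\lceil Cx/\log(2x)\rceil$ with $x=n/D^2$. For smaller $D$, use Theorem 1. ∎

## 4. Low-rank noise blurs every sketch

Identify $\mathbb R^{n\times n}$ with $\mathbb R^n\otimes\mathbb R^n$, so that $xy^{\mathsf T}=x\otimes y$. Fix $P:\mathbb R^n\otimes\mathbb R^n\to\mathbb R^k$ with $PP^{\mathsf T}=I_k$. From now on $x$ and $y$, with any subscripts or accents, are independent standard Gaussian vectors in $\mathbb R^n$.

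For a positive definite $k\times k$ matrix $\Gamma$, put $\psi(\Gamma)=1/\|\Gamma^{-1}\|_F$. This is monotone in $\Gamma$.

**Lemma 5.** Let $\Gamma\succ0$ be fixed and $\Gamma'=\Gamma+P(xx^{\mathsf T}\otimes I+I\otimes yy^{\mathsf T})P^{\mathsf T}$. Then
$$\mathbb E\min\{\psi(\Gamma')-\psi(\Gamma),\ \psi(\Gamma)\}\ge\frac1{8(\sqrt k+3\operatorname{tr}\Gamma^{-1})}.$$

*Proof.* Put $Q=P^{\mathsf T}\Gamma^{-1}P$, $\Phi=\operatorname{tr}Q$, $U=\operatorname{tr}Q^2$ and $U'=\operatorname{tr}\Gamma'^{-2}$. Then $\sqrt U\le\Phi\le\sqrt{kU}$.

Let $Q_1$ and $Q_2$ be the partial traces of $Q$ acting on the first and second factor. Thus $Q_2=\sum_i(e_i\otimes I)^{\mathsf T}Q(e_i\otimes I)$. Let $\Pi$ be the spectral projection of $Q_1\otimes I-I\otimes Q_2$ for $[0,\infty)$, and let $M=Q_1^{1/2}\otimes Q_2^{1/2}$. In a product eigenbasis of $Q_1$ and $Q_2$ one sees that
$$\Pi(I\otimes Q_2)\Pi\preceq M,\qquad(I-\Pi)(Q_1\otimes I)(I-\Pi)\preceq M,\qquad\|M\|_F=\Phi .$$
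We may assume $\operatorname{tr}(\Pi Q^2)\ge U/2$. Otherwise exchange the two factors and use $I-\Pi$ and $y$ in what follows.

Let $X=x\otimes I$, an $n^2\times n$ matrix. Adding only the $x$-term to $\Gamma$ changes $Q$ into
$$Q''=Q-QX(I+X^{\mathsf T}QX)^{-1}X^{\mathsf T}Q,$$
by Woodbury's formula. We have $0\preceq Q''\preceq Q$ and $U'\le\operatorname{tr}Q''^2$. Therefore
$$U-U'\ge\operatorname{tr}[(Q-Q'')Q]=\operatorname{tr}\big[B^{\mathsf T}(I+X^{\mathsf T}QX)^{-1}B\big],\qquad B=X^{\mathsf T}Q^{3/2}.$$

For $R\succ0$ and any $V$, we have $\operatorname{tr}B^{\mathsf T}R^{-1}B\ge2\operatorname{tr}V^{\mathsf T}B-\operatorname{tr}V^{\mathsf T}RV$. Take $V=\alpha X^{\mathsf T}\Pi Q^{1/2}$ with a scalar $\alpha>0$. Since $\mathbb EXX^{\mathsf T}=I$,
$$\mathbb E(U-U')\ge\alpha U-\alpha^2\Phi-\alpha^2\,\mathbb E\Big\|\sum_{i,j}\langle x,e_i\rangle\langle x,e_j\rangle N_{ij}\Big\|_F^2,$$
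where $N_{ij}=Q^{1/2}(e_ie_j^{\mathsf T}\otimes I)\Pi Q^{1/2}$.

By Wick's formula and Cauchy–Schwarz, the last expectation is at most
$$\Big\|\sum_iN_{ii}\Big\|_F^2+2\sum_{i,j}\|N_{ij}\|_F^2=\|Q^{1/2}\Pi Q^{1/2}\|_F^2+2\operatorname{tr}[Q\,\Pi(I\otimes Q_2)\Pi].$$
This is at most $U+2\operatorname{tr}(QM)\le3\Phi\sqrt U$. Optimizing $\alpha$ gives
$$\mathbb E(U-U')\ge\frac{U^2}{4\Phi(1+3\sqrt U)} .$$

By convexity of $U\mapsto U^{-1/2}$, the minimum in the lemma is at least $(U-U')/(2U^{3/2})$. Its expectation is thus at least $1/(8\Phi/\sqrt U+24\Phi)$. Now use $\Phi/\sqrt U\le\sqrt k$. ∎

Define
$$\Gamma_r=\sum_{i=1}^rP(x_ix_i^{\mathsf T}\otimes I+I\otimes y_iy_i^{\mathsf T})P^{\mathsf T}.$$

**Lemma 6.** There is an absolute $C_0$ such that, if $r\ge C_0\sqrt k$, then with probability at least $0.99$ the matrix $\Gamma_r$ is invertible and
$$\|\Gamma_r^{-1}\|_F\le C_0\sqrt k/r .$$

*Proof.* We first prove a hitting-time bound.

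$(*)$ *Fix $\lambda\ge0$ and $h>0$. Suppose $\operatorname{tr}(\Gamma_i+\lambda I)^{-1}\le7\sqrt k$ from some stopping time on. Then the expected further time until $\psi(\Gamma_i+\lambda I)\ge h$ is at most $352h\sqrt k$.*

Indeed, while $\psi<h$, Lemma 5 shows that each step raises $\min(\psi,2h)$ by at least $1/(176\sqrt k)$ in conditional expectation. The total rise is at most $2h$. This proves $(*)$.

Let $\lambda_j=4^{-j}\sqrt k$. Let $\tau_j$ be the first $i$ such that
$$\operatorname{tr}(\Gamma_i+\lambda_lI)^{-2}\le2^l\qquad\text{for all }0\le l\le j .$$
These inequalities persist as $i$ grows, and $\tau_0=0$. For $i\ge\tau_{j-1}$, the resolvent identity gives
$$\operatorname{tr}(\Gamma_i+\lambda_jI)^{-1}\le\frac k{\lambda_0}+\sum_{l<j}4(\lambda_l-\lambda_{l+1})\operatorname{tr}(\Gamma_i+\lambda_lI)^{-2}\le7\sqrt k .\tag{8}$$
By $(*)$ with $h=2^{-j/2}$, we get $\mathbb E(\tau_j-\tau_{j-1})\le352\cdot2^{-j/2}\sqrt k$. Hence $\tau=\sup_j\tau_j$ has expectation $O(\sqrt k)$.

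For $i\ge\tau$, inequality (8) holds for every $j$. So $\Gamma_i$ is invertible and $\operatorname{tr}\Gamma_i^{-1}\le7\sqrt k$. Apply $(*)$ once more with $\lambda=0$. The first time that $\psi(\Gamma_i)\ge h$ then has expectation at most $C(1+h)\sqrt k$. Take $h=r/(C_0\sqrt k)\ge1$ and use Markov's inequality. ∎

## 5. Two indistinguishable random matrices

### 5.1 The priors

Put $K=\lceil2\log_2n\rceil$. Given an integer $J\ge1$ and a real $L\ge8$, let $b_i=L^{-i}$ and
$$\omega(z)=z\,T_K(1-2z/K^2)\prod_{i=1}^J(z-b_i).$$
The zeros of $\omega$ are simple. They are $0$, the $b_i$, and the points
$$v_\ell=K^2\sin^2\frac{(2\ell-1)\pi}{4K}\qquad(1\le\ell\le K),$$
which satisfy $v_\ell\asymp\ell^2$ and $v_\ell\ge1/4$.

Give each zero $z$ the weight $w(z)=1/\omega'(z)$. By Lagrange interpolation, $\sum_zw(z)z^j=0$ for $0\le j\le K$. In particular, the positive and negative parts of $w$ have the same mass. Normalizing them gives **two probability measures $\pi_0,\pi_1$ on $[0,K^2]$ with the same first $K$ moments**. We choose the labels later.

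With constants depending only on $J$,
$$|w(0)|=L^{J(J+1)/2},\qquad|w(b_i)|\asymp L^{i(J+1/2)-i^2/2},\qquad|w(v_\ell)|\le C\ell^{-2J-1}.\tag{9}$$
The second estimate uses $|b_i-b_j|\asymp\max(b_i,b_j)$ for $i\ne j$, and $T_K(1-2b_i/K^2)\in[3/4,1]$. The latter holds because $|T_K'|\le K^2$ on $[-1,1]$.

For the third estimate, write $v_\ell=K^2\sin^2(\vartheta/2)$. The derivative of $T_K(1-2z/K^2)$ at $v_\ell$ has modulus $2/(K\sin\vartheta)\ge v_\ell^{-1/2}$. Also $v_\ell-b_i\ge v_\ell/2$.

### 5.2 The matrices

For $h\in\{0,1\}$ define $A_h=N+\Xi+S_h$, with independent summands
$$N=\frac1n\sum_{i=1}^r\big(x_i\tilde y_i^{\mathsf T}+\tilde x_iy_i^{\mathsf T}\big),\qquad\Xi=\frac{\sqrt\lambda}{n}\,G_0,\qquad S_h=\frac\theta n\sum_{i=1}^{\lfloor n/16\rfloor}\sqrt{\zeta_i}\;\bar x_i\bar y_i^{\mathsf T}.$$
Here $G_0$ is a standard Gaussian $n\times n$ matrix, and the $\zeta_i$ are independent with law $\pi_h$.

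Let $1\le k\le n^2$ and $r\ge C_0\sqrt k$. We use two settings:

* **(I)** $\lambda=n^{0.55}$ and $\Lambda=1$, with the extra assumption $r\le\sqrt k\log^3n$;
* **(II)** $\lambda=0$ and $\Lambda=\log n$.

In both settings, with a small absolute constant $c_4$, put
$$\theta^2=\frac{c_4\,r}{\Lambda\sqrt k\,\log^2n}.\tag{10}$$

**Proposition 7.** For large $n$, the images of $A_0$ and $A_1$ under any fixed linear map to $\mathbb R^k$ are within $0.02$ in total variation.

*Proof.* The map factors through some $P$ with $PP^{\mathsf T}=I_k$. Condition on $(x_i,y_i)_{i\le r}$ satisfying the conclusion of Lemma 6. Then $nP(N+\Xi)$ has law $N(0,\Gamma)$ with $\Gamma=\Gamma_r+\lambda I$. The operator $Q=P^{\mathsf T}\Gamma^{-1}P$ satisfies $\|Q\|_F\le C_0\sqrt k/r$. In setting (I) it also satisfies $\|Q\|\le1/\lambda$.

*Truncation.* The function $g(x)=\|Q(x\otimes I)\|_F$ has mean at most $\|Q\|_F$ and Lipschitz constant at most $\min(\|Q\|_F,\sqrt n\|Q\|)$. Given $x$, the function $y\mapsto|Q(x\otimes y)|$ has mean at most $g(x)$ and Lipschitz constant at most $\min(g(x),|x|\|Q\|)$. By Gaussian concentration, with probability at least $1-n^{-2}$,
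$$|Q(x\otimes y)|\le C\min\big\{\|Q\|_F\log n,\ \|Q\|_F+\sqrt{n\log n}\,\|Q\|\big\}.$$
So the event $\mathcal G=\{|Q(x\otimes y)|\le\sigma\}$ has probability at least $1-n^{-2}$, where $\sigma=C\Lambda\sqrt k/r$. If $c_4$ is small, then $\theta^2K^2\le1/(4\sigma)$.

*One term of $S_h$.* Let $f_\zeta$ be the density, with respect to $N(0,\Gamma)$, of the measure
$$\mathbb E_{x,y}\big[\mathbf 1_{\mathcal G}\,N(\theta\sqrt\zeta\,P(x\otimes y),\Gamma)\big].$$
Let $\xi=\langle Q(x\otimes y),x'\otimes y'\rangle$, and let $\mathcal G'$ be the event $\mathcal G$ for $(x',y')$. In $L^2(N(0,\Gamma))$,
$$\langle f_\zeta,f_{\zeta'}\rangle=\mathbb E\big[\mathbf 1_{\mathcal G}\mathbf 1_{\mathcal G'}\exp(\theta^2\sqrt{\zeta\zeta'}\,\xi)\big].$$

Given $(x,y)\in\mathcal G$, we have $\xi=x'^{\mathsf T}My'$ for a matrix $M$ with $\|M\|_F\le\sigma$. Conditionally,
$$\mathbb E\cosh(\xi/2\sigma)=\det(I-M^{\mathsf T}M/4\sigma^2)^{-1/2}\le2 .$$
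Hence $\mathbb E[\mathbf 1_{\mathcal G}\xi^{2j}]/(2j)!\le2(2\sigma)^{2j}$.

Now expand the exponential. Odd powers vanish by the symmetry $x\mapsto-x$. Since the first $K$ moments of the priors agree,
$$\Big\|\int f_\zeta\,d(\pi_1-\pi_0)\Big\|_2^2=\sum_{j>K}\frac{\theta^{4j}\,\mathbb E[\mathbf 1_{\mathcal G}\mathbf 1_{\mathcal G'}\xi^{2j}]}{(2j)!}\Big(\int\zeta^jd(\pi_1-\pi_0)\Big)^2\le2\sum_{j>K}(2\sigma\theta^2K^2)^{2j}\le4^{-K}.$$
So consider the Gaussian noise plus one term of $nPS_h$. Changing the prior of that term changes the law by at most $2^{-K}+n^{-2}\le2n^{-2}$ in total variation.

*All terms.* Change the priors one term at a time. The other terms are independent summands, and adding them cannot increase total variation. Including the failure probability in Lemma 6, the distance is at most $0.01+2/n$. ∎

**Testing criterion.** Suppose some number $z$ satisfies
$$\Pr[D\|A_0\|_p<z]\ge0.95\qquad\text{and}\qquad\Pr[\|A_1\|_p>z]\ge0.95 .$$
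Then no sketch of dimension $k$ achieves factor $D$. Otherwise the probabilities of $\{Z>z\}$ under $A_0$ and $A_1$ would differ by at least $1/3-0.1$. This contradicts Proposition 7, applied conditionally on the sketch's randomness.

## 6. Lower bounds

By (S2), with probability $1-e^{-cn}$, the leading $\lfloor n/16\rfloor$ singular values of $S_h$ are within a factor $4$ of the sorted numbers $\theta\sqrt{\zeta_i}$. Together with the tail bound in (S2), this gives, for each fixed $a>0$,
$$\mathbb E\|S_h\|_{2a}^{2a}\asymp n\theta^{2a}\int\zeta^a\,d\pi_h,\tag{11}$$
with constants depending only on $a$.

### 6.1 The lower bound in Theorem 2

Let $k=k_1(n,D)\ge1$ and $r=\lceil C_0\sqrt k\rceil$. Use setting (I) if $D\le n^{1/10}$, and setting (II) otherwise. By (10), $\theta\asymp1/(\sqrt\Lambda\log n)$.

Take $J=1$ and $L=C_3D^2$ with $C_3$ large. Let $\pi_1$ be the prior containing $b_1=1/L$. By (9), with absolute constants,
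$$\pi_1(\{1/L\})\ge c,\qquad\int\sqrt\zeta\,d\pi_0\le C/L .$$
Hence $\|S_1\|_1\ge cn\theta/\sqrt L$ with probability $1-o(1)$, while $\mathbb E\|S_0\|_1\le Cn\theta/L$. Also $\mathbb E\|N\|_1\le2r$, and $\mathbb E\|\Xi\|_1\le\sqrt{\lambda n}\le n\theta/L$ for large $n$.

Suppose $r\le n\theta/L$. By Markov's inequality and the triangle inequality, each of
$$\|A_0\|_1\le Cn\theta/L,\qquad\|A_1\|_1\ge(c\sqrt L-C)\,n\theta/L$$
holds with probability at least $0.95$. For $C_3$ large, the testing criterion gives a contradiction.

So $r>n\theta/L$. This means $k\ge cn^2/(D^4\Lambda\log^2n)$, which gives both lower bounds. ∎

### 6.2 The lower bound in Theorem 1

For small $\varepsilon$, the noise $N$ has larger norm than the signal $S_h$. We must show that it does not erase the gap between the two signals. We choose constants in the order $R$ (large), $L$, $\beta$ (small), $\delta$ (small), and then take $n$ large. Constants written $c_p,C_p$ depend only on $p$.

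**Step 1: the priors.** Take $J=q+1$. By (9),
$$|w(b_i)|\,b_i^s\asymp L^{e(i)},\qquad e(i)=i\,(q-s+3/2)-i^2/2 .$$
Since $0<q-s<1$, the function $e$ has its unique integer maximum at $i=2$, and $e(2)>0$. Also $\sum_\ell|w(v_\ell)|(1+v_\ell^q)\le C_p$.

Let $\pi_1$ be the prior containing $b_2$, and put $\mu=\int\zeta^sd\pi_1$. Given $R$, a sufficiently large constant $L$ gives, uniformly in $n$,
$$\int\zeta^sd\pi_0\le\mu/R,\qquad\mu\ge c(p,R),\qquad\int\zeta^qd\pi_h\le C(p,R).\tag{12}$$

**Step 2: low-rank matrices preserve the gap.** For a fixed matrix $B$ put
$$g(B)=\mathbb E\|B+S_1\|_p^p-\mathbb E\|B+S_0\|_p^p,\qquad\Delta_B(u)=\mathbb EF_{B+S_1}(u)-\mathbb EF_{B+S_0}(u).$$
We claim that if $\operatorname{rank}B\le\beta n$, then
$$|g(B)-g(0)|\le C(p,R)\,n\theta^p\beta^{1-s/q}.\tag{13}$$

Interlacing gives $|F_{B+S}(u)-F_S(u)|\le\operatorname{rank}B$ for every $S$. So $|\Delta_B-\Delta_0|\le2\beta n$.

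For a second bound, let $\widetilde A=\begin{pmatrix}0&A\\A^{\mathsf T}&0\end{pmatrix}$. Then $\operatorname{tr}(I+\mathrm i\sqrt u\widetilde A)^{-1}=2(n-F_A(u))$. Put $Y=(I+\mathrm i\sqrt u\widetilde B)^{-1}$ and $V=-\mathrm i\sqrt u\,\widetilde S_h$. We have
$$(Y^{-1}-V)^{-1}=\sum_{j<2q}(YV)^jY+(YV)^{2q}(Y^{-1}-V)^{-1}.$$
Averaging the finite sum over the Gaussian vectors removes all odd powers of each $\sqrt{\zeta_i}$. What remains is a polynomial in the $\zeta_i$ of degree less than $q\le K$. Its expectation is the same for $h=0$ and $h=1$.

Both resolvents have norm at most $1$. By Hölder's inequality, the trace of the remainder has modulus at most $2u^q\|S_h\|_{2q}^{2q}$. By (11) and (12), $|\Delta_B(u)|\le Cn(u\theta^2)^q$ for every $B$.

Inserting both bounds into (2) gives
$$|g(B)-g(0)|\le Cn\int_0^\infty\min\{(u\theta^2)^q,\beta\}\,\frac{du}{u^{s+1}},$$
which is (13).

For large $R$, (11) and (12) give $g(0)\ge2c_pn\theta^p\mu$. Fix $\beta\le1$ so small that $g(B)\ge c_pn\theta^p\mu$ whenever $\operatorname{rank}B\le\beta n$.

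**Step 3: parameters.** Let $m=\lfloor\delta n/\gamma\rfloor$ and $k=m^2$. Take
$$r=\lceil C_0m\rceil\quad\text{if }p<2,\qquad r=\lfloor\beta n/2\rfloor\quad\text{if }p>2 .$$
For small $\delta$ we have $C_0m\le r\le\beta n/2$. Also $r/m=O(\log^2n)$, so setting (I) applies. By (10), $c/\log n\le\theta=O(1)$.

For $p<2$ we have $\gamma\ge\varepsilon\log^pn$, and for $p>2$ we have $\gamma\ge\varepsilon^{2/p}\log^2n$. In both cases (10) gives
$$\frac{\varepsilon r}{n\theta^p}\le C\delta^{\max(1,s)},\tag{14}$$
with $C$ independent of $\delta$.

Let $M_h=\mathbb E\|N+S_h\|_p^p$. Since $\operatorname{rank}N\le2r\le\beta n$, Step 2 gives
$$M_1-M_0\ge c_pn\theta^p\mu\ge cn/\log^pn .$$
By (S2), $\mathbb E\|N\|_p^p\le C_pr$. The quasi-triangle inequality, (11) and (12) then give $M_0\le C_p(r+n\theta^p\mu/R)$. Therefore
$$\frac{\varepsilon M_0}{M_1-M_0}\le C_p\Big(\frac{\varepsilon r}{n\theta^p\mu}+\frac{\varepsilon_0}R\Big).$$
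We also have $(1+\varepsilon)^p-1\le C(p,\varepsilon_0)\,\varepsilon$. By (14), taking $R$ large and then $\delta$ small gives
$$(1+\varepsilon)^pM_0\le M_0+\tfrac12(M_1-M_0).\tag{15}$$

**Step 4: concentration.** By (S2) and $\theta\sqrt{\zeta_i}=O(\log n)$, the norm $\|N+S_h\|$ is $O(\log n)$, both with probability $1-o(1)$ and in $L^{2p}$.

The matrix $N+S_h$ is a sum of at most $2n$ independent terms of rank at most one. Resample one of them. By interlacing, $\|N+S_h\|_p^p$ changes by at most twice the $p$-th power of the larger of the two operator norms. The Efron–Stein inequality gives
$$\operatorname{Var}\|N+S_h\|_p^p=O(n\log^{2p}n).$$

Finally, $\|\Xi\|\le n^{-1/5}$ with probability $1-o(1)$. By Weyl's inequality, adding $\Xi$ then changes $\|\cdot\|_p^p$ by $O(n^{1-c})$. So with probability $1-o(1)$,
$$\|A_h\|_p^p=M_h+o(M_1-M_0),$$
uniformly in $\varepsilon\le\varepsilon_0$.

By (15), the testing criterion holds with $D=1+\varepsilon$ and $z^p=M_0+\frac34(M_1-M_0)$. Hence $k_p(n,1+\varepsilon)>\lfloor\delta n/\gamma\rfloor^2$. ∎
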